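\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\ff}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\title{Forbidding just one intersection for integer sequences of linear length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
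\maketitle

\begin{abstract}
We consider the Erd\H{o}s--S\'os problem for words: how large can $\ff\subset[m]^n$ be if no two of its words agree in exactly $t-1$ coordinates? We determine the maximum and all extremal families for every $m\ge3$ and every $n\ge Ct$, where $C$ is an absolute constant. Earlier solutions needed either $n$ super-exponential in $t$ (Keevash, Lifshitz, Long and Minzer), or $m$ of order at least $t^{300}$ and $n$ of order at least $t^3\ln t$ (Iarovikova, Noskov, Sokolov and Terekhov). We also show that $C$ must be at least $3$, and that $n\ge3t$ suffices when $m$ is large in terms of $t$. The main tool is a removal theorem with exponentially small error, obtained by comparing a rank bound with an entropy bound.
\end{abstract}

\tableofcontents

\section{Introduction}

The following question goes back to Erd\H{o}s and S\'os.

\begin{problem}\label{p:sets}
How many $k$-subsets of $[n]=\{1,\dots,n\}$ can one choose so that no two have exactly $t-1$ common elements?
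\end{problem}

If all intersections of size less than $t$ are forbidden, the answer is the complete intersection theorem of Ahlswede and Khachatrian~\cite{AK97}. In wide ranges of the parameters, forbidding the single size $t-1$ has the same effect. This was shown by Frankl and F\"uredi~\cite{FF} for $k\ge2t$ and $n\ge n_0(k)$, by Keller and Lifshitz~\cite{KeL} and Ellis, Keller and Lifshitz~\cite{EKL} for fixed $t$ and $k$ up to almost $n/2$, and by Kupavskii and Zakharov~\cite{KZ} for certain polynomially related $n,k,t$.

This paper concerns the analogue for words. For $x,y\in[m]^n$ put $\agr(x,y)=|\{i:x_i=y_i\}|$. A family $\ff\subset[m]^n$ is \emph{$j$-avoiding} if $\agr(x,y)\ne j$ for all $x,y\in\ff$, and \emph{$t$-agreeing} if $\agr(x,y)\ge t$ for all $x,y\in\ff$.

\begin{problem}\label{p:codes}
How large can a $(t-1)$-avoiding family in $[m]^n$ be?
\end{problem}

The natural candidates are the $t$-agreeing families
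\[
\cS_{t,r}=\{x\in[m]^n: |\{i\in[t+2r]:x_i=1\}|\ge t+r\}.
\]
We call their isomorphic copies \emph{balls}, where an isomorphism permutes the coordinates and the letters in each coordinate. Copies of $\cS_{t,0}$ are \emph{$t$-stars}. Ahlswede and Khachatrian~\cite{AK98} and Frankl and Tokushige~\cite{FT} showed that the maximum size of a $t$-agreeing family is attained by a ball. Keevash, Lifshitz, Long and Minzer extended this to Problem~\ref{p:codes} for very long words.

\begin{theorem}[\cite{KLLM}]\label{t:KLLM}
If $m\ge3$ and $n\ge n_0(t)$, then every largest $(t-1)$-avoiding family in $[m]^n$ is a ball.
\end{theorem}

Their $n_0(t)$ is super-exponential. Kupavskii and Zakharov~\cite{KZ} obtained a structural result with polynomial dependence on $t$, assuming in addition that each of $m,n$ is large compared with the logarithm of the other. Iarovikova, Noskov, Sokolov and Terekhov then proved an exact result without this assumption.

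\begin{theorem}[\cite{INST}]\label{t:INST}
There is a constant $K$ such that for $t\ge2$, $m\ge Kt^{300}$ and $n\ge Kt^3\ln t$, every largest $(t-1)$-avoiding family in $[m]^n$ is a $t$-star.
\end{theorem}

Our main result covers every alphabet with at least three letters, and needs only linear length.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that the following holds for all $t\ge1$, $m\ge3$ and $n\ge Ct$. If $\ff\subset[m]^n$ is $(t-1)$-avoiding, then
\[
|\ff|\le\max_r|\cS_{t,r}|,
\]
with equality only if $\ff$ is a ball. In particular, for $m\ge t+2$ we have $|\ff|\le m^{n-t}$, with equality only for $t$-stars.
\end{theorem}

The condition $m\ge3$ is necessary, because the binary words of even weight avoid all odd distances. The binary problem was solved for $t\ge3$ and $n\ge(t+1)^2$ by Jiang and Yang~\cite{JY}. The condition on $n$ is optimal up to the value of $C$.

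\begin{proposition}\label{p:lower}
Some $(t-1)$-avoiding family in $[m]^n$ is larger than every ball if
\begin{enumerate}
\item[(a)] $t\ge2$, $m\ge2t$ and $2t\le n\le3t-2$; or
\item[(b)] $m\ge7$ is fixed, $t$ is large and $3t\le n\le3t+c_m\sqrt t$, for a suitable $c_m>0$.
\end{enumerate}
\end{proposition}

For very large alphabets, part (a) gives the true threshold to within one.

\begin{theorem}\label{t:large}
For every $t\ge2$ there is $m_0(t)$ such that, for $m\ge m_0(t)$ and $n\ge3t$, every largest $(t-1)$-avoiding family in $[m]^n$ is a $t$-star.
\end{theorem}

\noindent\textbf{\textit{Remark.}} Our constant $C$ is very large, and we do not determine the best one. By Proposition~\ref{p:lower}(b), no condition of the form $n\ge3t+O(1)$ suffices for all $m\ge3$. We leave open whether $n\ge(3+o(1))t$ does.

\medskip
Theorem~\ref{t:main} rests on the following removal theorem, which makes no assumption on the size of the family.

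\begin{theorem}\label{t:removal}
There is an absolute constant $C$ such that, for $m\ge3$ and $n\ge Ct$, every $(t-1)$-avoiding $\ff\subset[m]^n$ contains a $t$-agreeing family $\cG$ with $|\ff\setminus\cG|\le e^{-n/200}m^{n-t}$.
\end{theorem}

The overall plan, approximation followed by stability, is that of~\cite{EKL,KLLM}. Our approximation step is different and uses neither hypercontractivity nor regularity. It draws on the linear algebra method~\cite{FW,Fr,LNP}, on the splitting of a distance into primes due to Keevash and Long~\cite{KL}, and on random colourings of spread families~\cite{ALWZ,KZ}.

Sections~\ref{s:not} and~\ref{s:pre} contain notation and tools. Section~\ref{s:cross} proves the key lemma, and Section~\ref{s:removal} derives Theorem~\ref{t:removal} from it. Section~\ref{s:stab} establishes stability, and Section~\ref{s:large} treats large alphabets. Theorems~\ref{t:main} and~\ref{t:large} are deduced in Section~\ref{s:main}. Proposition~\ref{p:lower} is proved in the appendix.

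\section{Notation}\label{s:not}

Throughout, $m\ge3$ and $s=t-1$. Theorems~\ref{t:main} and~\ref{t:removal} are known or trivial for $t=1$, so we assume $t\ge2$. We write $\dist$ for the Hamming distance, and $\mu$ for the uniform probability measure on whichever space $[m]^Z$ contains the family in question.

A \emph{restriction} is a pair $(Z,z)$ with $Z\subset[n]$ and $z\in[m]^Z$. We write $x_Z$ for the part of a word $x$ on $Z$, and put
\[
\ff(Z\to z)=\{x_{[n]\setminus Z}:x\in\ff,\ x_Z=z\},\qquad \pi_Z(\ff)=\{x_Z:x\in\ff\}.
\]
Note that $\mu(\pi_Z(\ff))$ does not increase when $Z$ grows. Entropy $H$ and mutual information $I$ are taken with natural logarithms.

We fix $\eps=10^{-5}$. In Sections~\ref{s:removal} and~\ref{s:stab} we assume $n\ge Ct$, where $C$ is a sufficiently large absolute constant. There, any factor $e^{O(t)}$ and any $\binom nj$ with $j\le t$ is at most $e^{\eps n}$.

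\section{Preliminaries}\label{s:pre}

\subsection{Optimal balls}

Put $r^*=\lfloor(t-1)/(m-2)\rfloor$ and $w=\mu(\cS_{t,r^*})$.

\begin{theorem}[\cite{AK98}; see also~\cite{FT}]\label{t:AK}
Let $n\ge t+2r^*$. Every $t$-agreeing $\cG\subset[m]^n$ has $\mu(\cG)\le w$. If equality holds, then $\cG$ is isomorphic to $\cS_{t,r}$ for some $r\le r^*$.
\end{theorem}

We call the families attaining equality \emph{optimal balls}. An optimal ball $\cB$ is determined by a set $J$ of $t+2r\le3t$ coordinates, its \emph{support}. Since $m^{1/(m-2)}\le3$, we have $m^r\le3^t$. Therefore
\begin{equation}\label{e:ball}
m^{|J|}\le9^tm^t,\qquad |\pi_J(\cB)|\le24^t,\qquad w\le24^tm^{-t}.
\end{equation}
We also use the following maximality property. If $\cB$ is determined by the coordinates in a set $J'$, then every $z'\in[m]^{J'}\setminus\pi_{J'}(\cB)$ agrees with some $z\in\pi_{J'}(\cB)$ in fewer than $t$ places. Otherwise we could add to $\cB$ all words extending $z'$.

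\subsection{Neighbourhoods}

For $\cP\subset[m]^N$, let $\Gamma_k(\cP)$ be the set of words that agree with some word of $\cP$ in exactly $k$ coordinates. The next lemma replaces the unbalanced cross-intersection estimates of~\cite{KLLM,INST}.

\begin{lemma}\label{l:nbhd}
For $0\le k\le N$ we have $\mu(\Gamma_k(\cP))\ge\mu(\cP)^{(1+k/N)/2}$.
\end{lemma}

\begin{proof}
We first prove $\mu(\Gamma_0(\cP))\ge\mu(\cP)^{1/2}$ by induction on $N$, starting from the trivial case $N=0$. Let $u\ge v$ be the square roots of the two largest among the numbers $\mu(\cP(\{N\}\to a))$, $a\in[m]$. The section of $\Gamma_0(\cP)$ at a letter $a$ contains $\Gamma_0(\cP(\{N\}\to b))$ for every $b\ne a$. Hence $\mu(\Gamma_0(\cP))\ge((m-1)u+v)/m$, while $\mu(\cP)\le(u^2+(m-1)v^2)/m$. The induction step follows from
\[
((m-1)u+v)^2-m(u^2+(m-1)v^2)=(m^2-3m+1)(u^2-v^2)+2(m-1)v(u-v)\ge0.
\]

For general $k$, let $X$ be uniform on $\cP\neq\varnothing$. By Shearer's inequality, some $k$-set $S$ has $H(X_S)\ge\frac kN\ln|\cP|$. Put $q_z=\PP(X_S=z)$. Applying the case $k=0$ to each $\cP(S\to z)$, and then Jensen's inequality, we get
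\[
\mu(\Gamma_k(\cP))\ge m^{-k}\sum_z\sqrt{q_zm^k\mu(\cP)}\ge\sqrt{\mu(\cP)\,m^{-k}e^{H(X_S)}}\ge\mu(\cP)^{(1+k/N)/2}.\qedhere
\]
\end{proof}

\subsection{Colourings and a rough bound}

A \emph{colouring} $W$ makes each pair $(i,a)$, consisting of a coordinate and a letter, red or blue. A word $x$ is red at $i$ if $(i,x_i)$ is red, and similarly for blue. For a set $L$ of coordinates, define
\[
\ff_L^W=\{z\in[m]^L:\ z=x_L=y_L\text{ for some }x,y\in\ff\text{ with $x$ red and $y$ blue outside $L$}\}.
\]
A red word and a blue word never agree. Hence \emph{if $\ff$ is $s$-avoiding, then so is $\ff_L^W$}.

This observation yields a bound with the correct power of $m$. For a prime forbidden distance the bound is Frankl's version~\cite{Fr} of the Frankl--Wilson theorem~\cite{FW}. As in~\cite{KL,KSZ}, we split a general distance into primes. The colourings allow us to do so with no loss in the exponent of $m$.

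\begin{lemma}\label{l:rough}
There is an absolute integer $C_0$ such that, for $N\ge C_0t$, every $s$-avoiding family in $[m]^N$ has measure at most $32^Nm^{-t}$.
\end{lemma}

\begin{proof}
Let $f(d)$ be the largest measure of an $s$-avoiding family in $[m]^{s+d}$, that is, of a family without the distance $d$. Let $p\ge t$ be a prime.

\textbf{Step 1: $f(p)\le4^pm^{-t}$.} Let $\ff\subset[m]^{s+p}$ be $s$-avoiding. Since $s+p<2p$, no distance between distinct words of $\ff$ is divisible by $p$. So the functions $y\mapsto1-\dist(x,y)^{p-1}$, $x\in\ff$, are linearly independent over $\mathbb F_p$. Each is a sum of functions of at most $p-1$ coordinates. Thus $|\ff|\le\binom{s+p}{p-1}m^{p-1}$, as required.

\textbf{Step 2: $f(d+p)\le f(p)+16^pf(d)$ for $d\ge1$.} Let $\ff\subset[m]^{s+d+p}$ be $s$-avoiding, and fix a set $Q$ of $s+p$ coordinates. Take a maximal collection $M$ of disjoint pairs $(x,y)$ of words of $\ff$ that coincide outside $Q$ and are at distance $p$. Among the unmatched words, those with given values outside $Q$ form an $s$-avoiding family in $[m]^Q$. So the unmatched words have measure at most $f(p)$.

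The set $Q$ has at most $4^p/2$ subsets. Hence at least $2\cdot4^{-p}|M|$ pairs differ on the same $p$-set. Let $L$ be its complement. In a uniformly random colouring, such a pair has $x$ red and $y$ blue outside $L$ with probability $4^{-p}$, and then $x_L\in\ff_L^W$. So for some $W$,
\[
2\cdot16^{-p}|M|\le m^p|\ff_L^W|\le f(d)\,m^{s+d+p}.
\]
The matched words therefore have measure at most $16^pf(d)$.

\textbf{Step 3.} By induction, $f(d)\le32^dm^{-t}$ whenever $d$ is a sum of primes, each at least $t$. Every sufficiently large odd $d$ is a sum of three primes, each at least $d/4$~\cite{BH}. From a large even $d$ we first subtract a prime in $[d/4,d/2]$. Thus every large $d$ is a sum of primes that are at least $d/8$. Apply this to $d=N-s$.
\end{proof}

\section{Cross-disagreement in families avoiding agreement one}\label{s:cross}

In this section $\cA,\cB\subset[m]^N$ are families such that $\agr(x,y)\ne1$ for all $x\in\cA$ and $y\in\cB$. We call $(x,y)\in\cA\times\cB$ a \emph{disagreeing pair} if $\agr(x,y)=0$. We show that every matching of such pairs is exponentially small. An entropy argument bounds the number of disagreeing pairs from above, and a rank argument shows that a large matching would force more of them.

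Both lemmas involve a set $L\subset[N]$, which is needed only for large $m$ and may be taken empty on a first reading.

\begin{lemma}\label{l:count}
For every $L\subset[N]$, the number $E$ of disagreeing pairs satisfies
\[
E\le4^{|L|}\,|\pi_L(\cA)|\,|\pi_L(\cB)|\Big(\frac{63}{128}m^2\Big)^{N-|L|}.
\]
\end{lemma}

\begin{proof}
Assume $E>0$, and let $(X,Y)$ be a uniformly random disagreeing pair. Define a random colouring $W$ by making every $(i,X_i)$ red and every $(i,Y_i)$ blue, and colouring all other pairs uniformly and independently. Both colours occur in each coordinate, so
\[
I(X,Y;W)\le N\ln(2^m-2)-N\ln2^{m-2}=N\ln\kappa,\qquad\text{where }\kappa=4-2^{3-m}.
\]
For each coordinate $i$, put
\[
\alpha_i=\{x_i:x\in\cA\text{ is red outside }i\},\qquad
\beta_i=\{y_i:y\in\cB\text{ is blue outside }i\}.
\]
These sets do not depend on the colours in coordinate $i$, and $X_i\in\alpha_i$, $Y_i\in\beta_i$. They are disjoint, since a common letter would give two words with agreement exactly one.

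Let $R_i$ be the number of red letters in $\alpha_i$, and $B_i$ the number of blue letters in $\beta_i$. Given $W$, the pair $(X_i,Y_i)$ takes at most $R_iB_i$ values. By subadditivity,
\[
\ln E=I(X,Y;W)+H(X,Y\,|\,W)\le N\ln\kappa+\ln\big(|\pi_L(\cA)||\pi_L(\cB)|\big)+\sum_{i\notin L}\EE\ln(R_iB_i).
\]
It remains to show that $\lambda_i:=\kappa\exp\EE\ln(R_iB_i)$ is at most $\frac{63}{128}m^2$.

Condition on $X$, $Y$ and the colours outside coordinate $i$. Put $a=|\alpha_i|$ and $b=|\beta_i|$, so that $a+b\le m$. Then $R_i-1$ and $B_i-1$ are independent binomial variables with parameters $(a-1,\frac12)$ and $(b-1,\frac12)$.

If $m=3$, the conditional mean of $\ln(R_iB_i)$ is at most $\frac12\ln2$, so $\lambda_i\le3\sqrt2<\frac{63}{128}\cdot9$. In general the conditional mean of $R_iB_i$ is $(a+1)(b+1)/4\le(m+2)^2/16$, so Jensen's inequality gives $\lambda_i\le\kappa(m+2)^2/16$. For $m=4$ this equals $\frac{63}{128}\cdot16$. For $m\ge5$ it is at most $0.49\,m^2<\frac{63}{128}m^2$.
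\end{proof}

The matrix in the next proof is the one used by Lov\'asz, Ne\v{s}et\v{r}il and Pultr~\cite{LNP} to bound the product dimension of a graph.

\begin{lemma}\label{l:match}
Let $(x^1,y^1),\dots,(x^M,y^M)$ be disagreeing pairs, with the $x^k$ distinct and the $y^k$ distinct. Then for every $L\subset[N]$,
\[
M\le2\cdot3^{|L|}e^{-N/128}\,m^{N-|L|}\sqrt{|\pi_L(\cA)|\,|\pi_L(\cB)|}.
\]
\end{lemma}

\begin{proof}
Consider the real matrix $P_{kl}=\prod_{i=1}^N(x^k_i-y^l_i)$. Expanding the product shows that its rank is at most $2^N$. Its diagonal entries are nonzero, and it has at most $E$ nonzero entries.

Join $k\ne l$ by an edge if $P_{kl}\ne0$ or $P_{lk}\ne0$. This graph has at most $E-M$ edges, so by Tur\'an's theorem it has an independent set of size at least $M^2/(2E)$. An independent set indexes a nonsingular diagonal submatrix. Hence, by Lemma~\ref{l:count},
\[
M^2\le2^{N+1}E\le2\cdot8^{|L|}\,|\pi_L(\cA)|\,|\pi_L(\cB)|\Big(\frac{63}{64}m^2\Big)^{N-|L|}.
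\]
Now use $63/64\le e^{-1/64}$ and $\sqrt8\,e^{1/128}<3$.
\end{proof}

\section{From avoiding families to agreeing families}\label{s:removal}

Lemma~\ref{l:match} with $L=\varnothing$ already gives Theorem~\ref{t:removal} when $n\ge Ct\ln m$. To remove the logarithm, we show that the factor $m^{-t}$ is visible on a small set of coordinates.

\subsection{Small projections}

\begin{lemma}\label{l:proj}
Let $\ff\subset[m]^n$ be $s$-avoiding, with $\mu(\ff)\ge e^{-n}m^{-4t}$. Then there are $\ff'\subset\ff$ and $L\subset[n]$ such that
\[
|L|\le\eps n,\qquad|\ff'|\ge e^{-\eps n}|\ff|,\qquad\mu(\pi_L(\ff'))\le e^{\eps n}m^{-t}.
\]
\end{lemma}

\begin{proof}
Fix a constant $\gamma\in(0,\eps/10)$ such that $[n]$ has at most $e^{\eps n/2}$ subsets of size at most $\gamma n$. Let $m_1$ be a constant that is large in terms of $\gamma$, and let $C$ be large in terms of $m_1$ and $C_0$. If $m<m_1$, then $m^t\le e^{\eps n}$ and we take $L=\varnothing$, $\ff'=\ff$. So assume $m\ge m_1$, and put $\ell=C_0t$.

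\textbf{Step 1: kernels.} Let $W$ be a uniformly random colouring. Call a restriction $(L,z)$ a \emph{kernel} if $\ell\le|L|\le\gamma n$ and $\PP(z\in\ff_L^W)\ge e^{-\eps n/2}$. By Lemma~\ref{l:rough}, the kernels on a fixed set $L$ have measure at most
\[
e^{\eps n/2}\,\EE\mu(\ff_L^W)\le e^{\eps n/2}32^{\gamma n}m^{-t}\le e^{\eps n}m^{-t}.
\]
If at least half of the words of $\ff$ extend a kernel, we finish by choosing the most popular $L$. Suppose instead that the family $\cR\subset\ff$ of words extending no kernel has $\mu(\cR)\ge\frac12e^{-n}m^{-4t}$.

\textbf{Step 2: a spread restriction.} Among the restrictions with $|Z|\ge\ell$, choose $(Z,z)$ maximizing $m^{-|Z|/2}\mu(\cR(Z\to z))$. By averaging, the maximum is at least $m^{-\ell/2}\mu(\cR)$. Hence
\[
|Z|\le\ell+8t+\frac{2(n+1)}{\ln m}\le\frac{\gamma n}2.
\]
Let $X,Y$ be independent and uniform on $\cG=\cR(Z\to z)$. Maximality gives $\PP(X_S=v)\le m^{-|S|/2}$ for all $S\subset[n]\setminus Z$ and $v\in[m]^S$. Therefore
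\begin{equation}\label{e:spread}
\EE\agr(X,Y)\le n/\sqrt m,\qquad\EE\,2^{\agr(X,Y)}=\sum_S\PP(X_S=Y_S)\le e^{n/\sqrt m}.
\end{equation}
With probability at least $\frac12$, the words $X,Y$ agree in at most $k=2n/\sqrt m\le\gamma n/2$ places. The number of restrictions on at most $k$ coordinates is at most $m^{2k}(1+1/m)^n\le e^{\eps n/10}$. So there are a restriction $(U,u)$ with $|U|\le k$ and a set $\cP$ of at least $\frac12e^{-\eps n/10}|\cG|^2$ pairs $(x,y)\in\cG^2$ that agree exactly on $U$ and have $x_U=u$.

\textbf{Step 3: second moment.} Put $L=Z\cup U$ and $N=n-|L|$. Let $\xi$ count the pairs $(x,y)\in\cP$ with $x$ red and $y$ blue outside $L$. Then $\EE\xi=4^{-N}|\cP|$. Two pairs $(x,y)$ and $(x',y')$ are both counted with probability at most $16^{-N}2^{\agr(x,x')+\agr(y,y')}$. By~\eqref{e:spread}, $\EE\xi^2\le16^{-N}|\cG|^4e^{2n/\sqrt m}$. Consequently,
\[
\PP(\xi>0)\ge\frac{(\EE\xi)^2}{\EE\xi^2}\ge\frac14e^{-\eps n/5-2n/\sqrt m}\ge e^{-\eps n/2}.
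\]
Thus $(L,(z,u))$ is a kernel. It is extended by a word of $\cR$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:removal}}

We remove the agreements $s-1,s-2,\dots,0$ in turn. Put $\ff_s=\ff$. Suppose that $0\le j<s$ and that $\ff_{j+1}\subset\ff$ is $(j+1)$-avoiding. Take a maximal collection $M$ of disjoint pairs $(x,y)$ of words of $\ff_{j+1}$ with $\agr(x,y)=j$. Deleting all matched words leaves a $j$-avoiding family $\ff_j$. We claim that
\begin{equation}\label{e:M}
|M|\le e^{-n/150}m^{n-t}.
\end{equation}
This implies the theorem, because $\cG=\ff_0$ is $t$-agreeing and $2te^{-n/150}\le e^{-n/200}$.

Suppose that~\eqref{e:M} fails. Apply Lemma~\ref{l:proj} to the family of first words of the pairs, obtaining a set $L_1$, and keep only the pairs whose first word lies in the resulting subfamily. Do the same for the second words of the remaining pairs, obtaining $L_2$. Both families are $s$-avoiding and have measure at least $e^{-n}m^{-4t}$. Finally, keep only the pairs with the most popular agreement set $J$. We are left with $M'\subset M$ such that $|M'|\ge e^{-3\eps n}|M|$. Put $L=L_1\cup L_2\cup J$, so that $|L|\le3\eps n$.

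For $z\in[m]^J$, let $M_z$ consist of the pairs of $M'$ with $x_J=y_J=z$. Let $\cA_z,\cB_z\subset[m]^{[n]\setminus J}$ be the families of their first and second words, with the coordinates in $J$ deleted. As $\ff_{j+1}$ is $(j+1)$-avoiding, no word of $\cA_z$ agrees with a word of $\cB_z$ in exactly one place. Put $a_z=|\pi_{L\setminus J}(\cA_z)|$ and $b_z=|\pi_{L\setminus J}(\cB_z)|$. Lemma~\ref{l:match}, applied with $L\setminus J$, gives
\[
|M_z|\le2\cdot3^{|L|}e^{-n/128}m^{n-|L|}\sqrt{a_zb_z}.
\]
Since $L$ contains $L_1$ and $L_2$, both $\sum_za_z$ and $\sum_zb_z$ are at most $e^{\eps n}m^{|L|-t}$. By the Cauchy--Schwarz inequality,
\[
|M|\le e^{3\eps n}\sum_z|M_z|\le2e^{8\eps n-n/128}m^{n-t}<e^{-n/150}m^{n-t},
\]
a contradiction.\qed

\section{Families close to an optimal ball}\label{s:stab}

The stability results of~\cite{EKL,KLLM} treat $t$ as a constant. We need versions that lose only a factor $e^{O(t)}$, uniformly in $m$.

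\subsection{Optimal balls are local maxima}

\begin{lemma}\label{l:local}
Let $\ff\subset[m]^n$ be $s$-avoiding, and let $\cB$ be an optimal ball with $\mu(\cB\setminus\ff)\le e^{-n/500}m^{-t}$. Then $\mu(\ff\setminus\cB)\le\frac12\mu(\cB\setminus\ff)$.
\end{lemma}

\begin{proof}
Write $\mu(\cB\setminus\ff)=\delta m^{-t}$, and let $J$ be the support of $\cB$. By maximality, for every $y\in\ff\setminus\cB$ there are $z\in\pi_J(\cB)$ and $0\le k\le s$ with $\agr(z,y_J)=s-k$. By~\eqref{e:ball}, a single pair $(z,k)$ serves all words of some $\cR\subset\ff\setminus\cB$ with $|\cR|\ge e^{-\eps n}|\ff\setminus\cB|$. Also by~\eqref{e:ball}, the complement of $\ff(J\to z)$ has measure at most $9^t\delta$.

Let $L\supset J$ be any set with $|L|\le2\eps n$, and put $\cP_L=\pi_{[n]\setminus L}(\cR)$. For $v\in\Gamma_k(\cP_L)$, choose $y\in\cR$ that agrees with $v$ in exactly $k$ places outside $L$. Consider a word that equals $z$ on $J$, differs from $y$ throughout $L\setminus J$, and equals $v$ outside $L$. It agrees with $y$ in exactly $s$ places, so it is not in $\ff$. Hence $(2/3)^{|L|}\mu(\Gamma_k(\cP_L))\le9^t\delta$. Since $k\le(n-|L|)/3$, Lemma~\ref{l:nbhd} gives
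\begin{equation}\label{e:PL}
\mu(\cP_L)\le\mu(\Gamma_k(\cP_L))^{3/2}\le e^{3\eps n}\delta^{3/2}.
\end{equation}

If $\mu(\cR)<m^{-4t}$, we use~\eqref{e:PL} with $L=J$ and get
\[
\mu(\cR)\le\mu(\cR)^{1/4}\mu(\cP_J)^{3/4}\le e^{3\eps n}\delta^{9/8}m^{-t}.
\]
Otherwise, Lemma~\ref{l:proj} gives $\cR'\subset\cR$ and a set $L_1$. With $L=L_1\cup J$ we get
\[
\mu(\cR)\le e^{\eps n}\mu(\cR')\le e^{\eps n}\mu(\pi_L(\cR'))\,\mu(\cP_L)\le e^{5\eps n}\delta^{3/2}m^{-t}.
\]
In both cases $\mu(\ff\setminus\cB)\le e^{6\eps n}\delta^{1/8}\cdot\delta m^{-t}$, and $e^{6\eps n}\delta^{1/8}\le e^{6\eps n-n/4000}\le\frac12$.
\end{proof}

\subsection{Stability for $t$-agreeing families}

Put $\eta=e^{-n/200}$. We call $\cG\subset[m]^n$ \emph{large} if it is $t$-agreeing and $\mu(\cG)\ge w-\eta m^{-t}$. Let $\Delta(\cG)=m^t\min_{\cB}\mu(\cB\setminus\cG)$, the minimum being over optimal balls.

\begin{lemma}\label{l:stab}
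Every large family $\cG$ has $\Delta(\cG)\le2\eta$.
\end{lemma}

We transform $\cG$ into an optimal ball by compressions and by the generating set argument of Ahlswede and Khachatrian~\cite{AK97}, in the weighted setting of~\cite{Fil}. We then undo the operations one at a time, in the spirit of~\cite{EKL,KLLM}. Errors do not accumulate, because for large $\cG$,
\begin{equation}\label{e:boot}
\Delta(\cG)\le e^{-n/500}\quad\Longrightarrow\quad\Delta(\cG)\le2\eta.
\end{equation}
Indeed, Lemma~\ref{l:local} then gives $\mu(\cG)\le w-\frac12\Delta(\cG)m^{-t}$.

\begin{proof}
Put $p=1/m$, and let $\mu_p$ denote the $p$-biased measure on set families. The \emph{lift} of $\cU\subset2^{[N]}$, where $N\le n$, is $\{x\in[m]^n:\{i\le N:x_i=1\}\in\cU\}$. It has measure $\mu_p(\cU)$, and it is $t$-agreeing if $\cU$ is $t$-intersecting. We use three kinds of moves $\cG\to\cG'$.
\begin{enumerate}
\item[(i)] \emph{Compression.} Fix $i$ and $a\ne1$. In every $x\in\cG$ with $x_i=a$, change $x_i$ to $1$ unless the resulting word is already in $\cG$.
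\item[(ii)] \emph{Shift.} Here $\cG$ is the lift of a $t$-intersecting up-set $\cU\subset2^{[N]}$. Fix $i<j\le N$. In every $A\in\cU$ with $j\in A$ and $i\notin A$, replace $j$ by $i$ unless the resulting set is already in $\cU$. This gives a $t$-intersecting up-set, and $\cG'$ is its lift.
\item[(iii)] \emph{Improvement.} Pass to a $t$-agreeing $\cG'$ with $\mu(\cG'\setminus\cG)\le6(\mu(\cG')-\mu(\cG))$.
\end{enumerate}
Moves (i) and (ii) are standard, and preserve both the measure and the $t$-agreeing property. So all three moves take large families to large families.

\textbf{Step 1: every large family can be moved to an optimal ball.} Compress until nothing changes. The family is now closed under changing a letter to $1$. Any two of its words $x,y$ have at least $t$ common ones, as we see by changing $x$ to $1$ wherever $x_i=y_i\ne1$. So the family lies in the lift of a $t$-intersecting up-set in $2^{[n]}$. Passing to this lift is an improvement.

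Put $n_1=t+\lfloor12t/m\rfloor$. Suppose that the current family is the lift of a $t$-intersecting up-set $\cU\subset2^{[N]}$ with $N>n_1$. We show how to decrease $N$. Shift until nothing changes, and put
\[
\cU_0=\cU\cap2^{[N-1]},\qquad\cD=\{A\subset[N-1]:A\notin\cU,\ A\cup\{N\}\in\cU\}.
\]
Measuring these two families in $2^{[N-1]}$, we have $\mu_p(\cU)=\mu_p(\cU_0)+p\mu_p(\cD)$. Every member of $\cU_0$ meets every member of $\cU_0\cup\cD$ in at least $t$ elements.

Suppose that $A,B\in\cD$, possibly equal, have $|A\cap B|<t$. Then $|A\cap B|=t-1$. Moreover $A\cup B=[N-1]$, since an element $i$ missed by both would give sets $A\cup\{i\}$ and $B\cup\{N\}$ in $\cU$ with only $t-1$ common elements. Thus $|A|+|B|=2h$, where $h=(N+t-2)/2$.

Form a random $\cD'\subset\cD$ as follows. According to a fair coin, take either all sets of size less than $h$ or all sets of size greater than $h$. Add the sets of size $h$ that miss a uniformly random element of $[N-1]$. By the previous paragraph, $\cU_0\cup\cD'$ is $t$-intersecting. Each member of $\cD$ is taken with probability at least
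\[
\frac{N-t}{2(N-1)}\ge\frac1{2+2t/(N-t)}\ge\frac1{2+m/6}\ge\frac65p.
\]
Fix an outcome with $\mu_p(\cD')\ge\frac65p\mu_p(\cD)$, and let $\cU'\subset2^{[N-1]}$ be the up-set generated by $\cU_0\cup\cD'$. Then $\rho=\mu_p(\cU'\setminus\cU_0)\ge\frac65p\mu_p(\cD)$. Passing to the lift of $\cU'$ adds words of measure at most $\rho$, and increases the measure by $\rho-p\mu_p(\cD)\ge\rho/6$. So it is an improvement.

We end with a large family determined by $n_1$ coordinates. Since $t+2r^*\le n_1$, both its measure and $w$ are integer multiples of $m^{-n_1}$. But $m^{-n_1}\ge81^{-t}m^{-t}>\eta m^{-t}$. So its measure is $w$, and by Theorem~\ref{t:AK} it is an optimal ball.

\textbf{Step 2: undoing a move.} Let $\cG\to\cG'$ be a move between large families, and let $\cB$ be an optimal ball, with support $J$, such that $\mu(\cB\setminus\cG')\le2\eta m^{-t}$. By Step~1, backward induction and~\eqref{e:boot}, it suffices to show that $\Delta(\cG)\le e^{-n/500}$.

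For an improvement, $\mu(\cG'\setminus\cG)\le6\eta m^{-t}$, so $\Delta(\cG)\le8\eta$.

For a compression, let $\sigma$ exchange the letters $1$ and $a$ in coordinate $i$, and put $K=\{i\}$. For a shift, let $\sigma$ exchange the coordinates $i$ and $j$, and put $K=\{i,j\}$. In both cases $\cG$ and $\cG'$ have equally many words in each orbit of the involution $\sigma$. If $K\cap J=\varnothing$, then $\cB$ is $\sigma$-invariant and $\Delta(\cG)\le2\eta$.

Otherwise put $J'=J\cup K$, $\cB'=\pi_{J'}(\cB)$ and $\zeta=3\cdot9^t\eta<\frac1{10}$. For $z\in[m]^{J'}$, let $g(z)=\mu(\cG(J'\to z))$ and $g'(z)=\mu(\cG'(J'\to z))$. We claim that $g'\ge1-\zeta$ on $\cB'$. If $J'=J$, this follows from~\eqref{e:ball}. If not, the move is a shift and $J'=J\cup\{l\}$ for some $l$. For fixed $z_J\in\pi_J(\cB)$, the average of $1-g'(z)$ over $z_l$ is at most $2\cdot9^t\eta$. As $\cG'$ is the lift of an up-set, $1-g'(z)$ takes its largest value at all $m-1$ letters $z_l\ne1$. This proves the claim. So every orbit $O$ of $\sigma$ on $[m]^{J'}$ satisfies
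\begin{equation}\label{e:orbit}
\sum_{z\in O}g(z)=\sum_{z\in O}g'(z)\ge(1-\zeta)|O\cap\cB'|.
\end{equation}
If $\agr(z,z')<t$, then $\cG(J'\to z)$ is disjoint from $\Gamma_0(\cG(J'\to z'))$, so Lemma~\ref{l:nbhd} gives
\begin{equation}\label{e:cross}
g(z')\le(1-g(z))^2.
\end{equation}

Let $\cC'=\{z:g(z)>2/5\}$, and let $\cC\subset[m]^n$ consist of all extensions of its members. By~\eqref{e:cross}, $\cC$ is $t$-agreeing. By~\eqref{e:orbit} and $|O|\le2$, we have $|O\cap\cC'|\ge|O\cap\cB'|$ for every orbit. Theorem~\ref{t:AK} now shows that equality holds for every orbit and that $\cC$ is an optimal ball.

Put $\theta=\max_{z\in\cC'}(1-g(z))<3/5$. By the maximality of $\cC$ and~\eqref{e:cross}, we have $g\le\theta^2$ outside $\cC'$. Applying~\eqref{e:orbit} to the orbit of a point that attains $\theta$ gives $\theta\le2\zeta+\theta^2$, whence $\theta\le5\zeta$. By~\eqref{e:ball},
\[
\Delta(\cG)\le m^t\mu(\cC\setminus\cG)\le5\zeta\cdot24^t\le e^{-n/500}.\qedhere
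\]
\end{proof}

\section{Case $n\ge3t$, $m\ge m_0(n)$}\label{s:large}

In this section $n\ge3t$ is fixed, and implicit constants may depend on $n$.

\begin{proposition}\label{p:fixed}
If $m$ is sufficiently large in terms of $n$, then every $s$-avoiding $\ff\subset[m]^n$ with $|\ff|\ge m^{n-t}$ is a $t$-star.
\end{proposition}

We use the delta-system method of Frankl and F\"uredi~\cite{FF}. Its basic tool is F\"uredi's theorem on $n$-partite hypergraphs. We state it for words, with the coordinates as the parts and with difference sets in place of intersections.

\begin{theorem}[\cite{Fu}]\label{t:Furedi}
There is $c(n)>0$ such that every nonempty $\ff\subset[m]^n$ has a subfamily $\ff^*$ with $|\ff^*|\ge c(n)|\ff|$ and the following property. The family
\[
\cD=\big\{\{i:x_i\ne y_i\}:y\in\ff^*\setminus\{x\}\big\}
\]
is the same for all $x\in\ff^*$, and it is closed under unions.
\end{theorem}

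Let $R$ be an inclusion-minimal set that meets every member of $\cD$. Then $x\mapsto x_R$ is injective on $\ff^*$. The next lemma is a form of the structural lemma of~\cite{FF}, which has a short proof in our range.

\begin{lemma}\label{l:own}
If $\ff$ is $s$-avoiding, then $|R|\le n-t$. If equality holds, then $\{i\}\in\cD$ for all $i\in R$.
\end{lemma}

\begin{proof}
Suppose that $|R|\ge n-t$. By minimality, for each $i\in R$ there is $D_i\in\cD$ with $D_i\cap R=\{i\}$. The set $E=\bigcup_iD_i\setminus R$ has at most $t$ elements, so it is covered by at most $t$ of the $D_i$. Adding the other $D_i$ one at a time, we find members of $\cD$ of every size from $2t$ to $|R|+|E|$. The size $n-t+1>2t$ is forbidden. Hence $|R|=n-t$ and $E=\varnothing$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fixed}]
\textbf{Step 1: decomposition.} Repeatedly remove from $\ff$ a subfamily given by Theorem~\ref{t:Furedi}, as long as it has $|R|=n-t$. At most $O(m^{n-t-1})$ words remain. To each removed word $x$ assign the \emph{core} $T=(J,x_J)$, where $J=[n]\setminus R$. Let $\ff_T$ be the family of words with core $T$. By Lemma~\ref{l:own}, for every $x\in\ff_T$ and $i\notin J$, some word of $\ff_T$ differs from $x$ exactly at $i$.

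Let $x\in\ff_T$ and $y\in\ff_{T'}$, where $T\ne T'$ have coordinate sets $J$ and $J'$. These words agree in at most $s$ places of $J\cap J'$. So if $\agr(x,y)>s$, we can lower the agreement by exactly one, moving $x$ within $\ff_T$ or $y$ within $\ff_{T'}$. Repeating this would produce agreement $s$. Hence $\agr(x,y)<s$, and $\dist(x,y)\ge n-t+2\ge2t+2$.

\textbf{Step 2: one core dominates.} We use a packing argument; a related one for binary words appears in~\cite{JY}. Let $\widehat\ff_T$ be obtained from $\ff_T$ by allowing arbitrary letters on $J$, so that $|\widehat\ff_T|=m^t|\ff_T|$. By Step~1 these families are pairwise at distance at least two, and their union has measure $1-O(1/m)$.

Take two independent uniform words, and turn the first into the second one coordinate at a time. All $n+1$ words on the way are uniform. So with probability $1-O(1/m)$ they all lie in the union, and then they lie in the same $\widehat\ff_T$. Thus $\sum_T\mu(\widehat\ff_T)^2\ge1-O(1/m)$, and some $\widehat\ff_T$ has measure $1-O(1/m)$. The $t$-star $\cB$ defined by this core $T=(J,z)$ has $|\cB\setminus\ff|=\delta m^{n-t}$ with $\delta=O(1/m)$.

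\textbf{Step 3: nothing lies outside.} Suppose that $\cP=\ff\setminus\cB$ is nonempty. Applying Theorem~\ref{t:Furedi} and Lemma~\ref{l:own} to $\cP$, and enlarging $R$ if necessary, we get an $(n-t)$-set $R$ with $|\cP|=O(|\pi_R(\cP)|)$. Since $n\ge3t$, there is a $t$-set $Q\subset R\setminus J$. Then $|\cP|=O(m^{n-t}\mu(\pi_Q(\cP)))$.

For $0\le k\le s$, let $\cP_k=\{y\in\cP:\agr(y_J,z)=s-k\}$. Take sets $S'\subset S\subset Q$ with $|S'|=k$ and $|S|=s$. For $y\in\cP_k$, no word of $\cB$ that agrees with $y$ on $S'$ and nowhere else outside $J$ can be in $\ff$. Hence $|\pi_{S'}(\cP_k)|(m-1)^{n-t-k}\le\delta m^{n-t}$, and so $\mu(\pi_S(\cP_k))=O(\delta)$. Summing over $k$ gives $\mu(\pi_S(\cP))=O(\delta)$ for every $(t-1)$-subset $S$ of $Q$.

By the Loomis--Whitney inequality, $\mu(\pi_Q(\cP))=O(\delta^{t/(t-1)})$. For large $m$ we obtain $0<|\cP|\le\frac12\delta m^{n-t}$, which contradicts $|\ff|\ge m^{n-t}$. Thus $\ff\subset\cB$, and so $\ff=\cB$.
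\end{proof}

\section{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\ff$ be $(t-1)$-avoiding with $\mu(\ff)\ge w$. By Theorem~\ref{t:removal}, it contains a $t$-agreeing family of measure at least $w-\eta m^{-t}$. Lemma~\ref{l:stab} gives an optimal ball $\cB$ with $\mu(\cB\setminus\ff)\le2\eta m^{-t}$. By Lemma~\ref{l:local},
\[
w\le\mu(\ff)=w-\mu(\cB\setminus\ff)+\mu(\ff\setminus\cB)\le w-\tfrac12\mu(\cB\setminus\ff).
\]
Hence $\cB\subset\ff$ and $\mu(\ff)=w$, that is, $\ff=\cB$. For $m\ge t+2$ we have $r^*=0$, so $\cB$ is a $t$-star.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large}]
Use Theorem~\ref{t:main} for $n\ge Ct$, and Proposition~\ref{p:fixed} for each of the finitely many $n$ with $3t\le n<Ct$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{p:lower}}

Let $a\ge u\ge0$ be integers, put $\ell=t+2a$, and suppose that $2\ell\le n\le3t-2+2u$. Fix disjoint $\ell$-sets $J_1,J_2\subset[n]$. For $i=1,2$, let $\ff_i$ consist of the words with at least $t+a$ ones in $J_i$ and at most $a-u$ ones in $J_{3-i}$.

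Each $\ff_i$ is $t$-agreeing. A word of $\ff_1$ and a word of $\ff_2$ agree in at most $a+(a-u)$ places of each $J_i$. In total they agree in at most
\[
n-2\ell+2(2a-u)=n-2t-2u\le t-2
\]
places. So $\ff=\ff_1\sqcup\ff_2$ is $(t-1)$-avoiding. If $\xi_a$ is binomial with parameters $(t+2a,1/m)$, then
\[
\mu(\ff)=2\mu(\cS_{t,a})\,\PP(\xi_a\le a-u).
\]

(a) Take $a=u=0$. Then $\mu(\ff)=2(1-1/m)^tm^{-t}>m^{-t}=w$.

(b) Fix $m\ge7$, let $t\to\infty$, and consider $a=t/(m-2)+O(\sqrt t)$. We have
\[
\mu(\cS_{t,a})=\sum_{k\ge0}\PP(\xi_a=t+a+k).
\]
The first term equals $(m-1)^{-t}\PP(\xi_a=a)$. The ratio of consecutive terms is $\frac{a-k}{(t+a+k+1)(m-1)}$. This is at most $\frac12$, and tends to $(m-1)^{-2}$ for each fixed $k$. Hence
\[
\mu(\cS_{t,a})=(1+o(1))\frac{(m-1)^{-t}}{1-(m-1)^{-2}}\,\PP(\xi_a=a).
\]
The variance of $\xi_a$ is asymptotic to $\sigma^2=\frac{(m-1)t}{m(m-2)}$, and $a-\EE\xi_a=((m-2)a-t)/m$. For $a=r^*$ this difference is $O(1)$. Choose $a$ so that it is $\sigma/2+O(1)$, and put $u=\lfloor\sigma/4\rfloor$. By the local and integral de Moivre--Laplace theorems,
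\[
\mu(\ff)/w\to2e^{-1/8}\Phi(1/4)>1.05,
\]
where $\Phi$ is the standard normal distribution function. Finally, $2\ell=(\frac{2m}{m-2}+o(1))t<3t$. So the construction applies whenever $3t\le n\le3t-2+2u$, and $u$ has order $\sqrt t$.\qed

\end{document}
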